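# Optimal lower bounds for the resonances of obstacles with a rotational symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** In odd dimension $n$, an obstacle has at most $Cr^n$ scattering resonances of modulus at most $r$. Whether this order is always attained is a long-standing question. We answer it affirmatively for every obstacle of positive volume that is invariant under a one-parameter group of rotations, in particular for every solid of revolution in $\mathbb R^3$. No convexity, star-shapedness, trapping or genericity condition is imposed, and for the Dirichlet problem no regularity is needed. The lower bound $cr^n$ holds for all large $r$ and in every conic neighbourhood of the real axis. It extends to symmetric penetrable media and metrics of nonzero relative volume. More precisely, each large angular momentum $m$ carries at least $cm^{n-1}$ resonances near an explicit frequency.

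## 1. Introduction

Consider the acoustic wave equation

$$
b(x)\,u_{tt}=\nabla\cdot\big(A(x)\nabla u\big)\quad\text{in }\Omega=\mathbb R^n\setminus K,\qquad n\ge3\text{ odd}.
\tag{1.1}
$$

Here $K$ is the obstacle, and $b$, $A$ describe the medium. Fix an open ball $B=B(0,R_0)$. We make the following assumptions.

**(S1)** $K\subset B$ is compact and may be empty. Either the Dirichlet condition is imposed and $K$ is arbitrary, or $\Omega$ has Lipschitz boundary and the condition is $\nu\cdot A\nabla u+\gamma u=0$. Here $\nu$ is the outer normal of $\Omega$ and $0\le\gamma\in L^\infty(\partial\Omega)$.

**(S2)** The function $b$ and the real symmetric matrix $A$ are measurable, bounded and uniformly positive. They equal $1$ and $I$ outside a compact subset of $B$. They are smooth on an open set $\Omega'\subset\Omega$ with $|\Omega\setminus\Omega'|=0$.

**(S3)** There is a nontrivial group of rotations $\mathcal R_\alpha=e^{\alpha G}$, of least period $2\pi$, which preserves $K$, $\gamma$ and $b$ and satisfies $A(\mathcal R_\alpha x)=\mathcal R_\alpha A(x)\mathcal R_\alpha^T$.

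*Obstacle scattering* is the case $b=1$, $A=I$. Let $P=-b^{-1}\nabla\cdot A\nabla\ge0$ be the self-adjoint operator on $L^2(\Omega,b\,dx)$ defined by the corresponding quadratic form. The resolvent $R(\lambda)=(P-\lambda^2)^{-1}$ continues meromorphically from $\operatorname{Im}\lambda>0$ to $\mathbb C$ as an operator $L^2_{\rm comp}\to L^2_{\rm loc}$. Its poles are the *resonances*, and the multiplicity of a nonzero resonance is the rank of the residue. Counting with multiplicity, put

$$
N(r)=\#\{\lambda:\ 0<|\lambda|\le r\},\qquad
N_\theta(r)=\#\{\lambda:\ 0<|\lambda|\le r,\ |\arg\lambda|\le\theta\}.
$$

Melrose [15] proved $N(r)\le Cr^n$ for obstacles. Sjöstrand and Zworski [19] and Vodev [23] extended this to general compactly supported perturbations.

Lower bounds in odd dimensions are much weaker. For a general obstacle the best known order is $r^{n-1}$. It goes back to the count of purely imaginary resonances by Lax and Phillips [14] and Beale [1]. The resonance bands of convex obstacles with pinched curvature [20] also have order $r^{n-1}$ each. The order $r^n$ is known for the ball [22]. It is also known when a large set of rays is trapped, for example near a nondegenerate elliptic periodic ray [21] or inside a slow, strictly convex penetrable body [2].

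For potentials, maximal growth is known for certain radial ones [24] and for generic ones [5, 6, 8]. In even dimensions, Christiansen [4] proved maximal order of growth for all smooth obstacles, by an argument that uses the logarithmic branching of the resolvent. See [9, 25] for surveys.

Our main result gives the optimal order for all obstacles with a continuous symmetry.

**Theorem 1.1.** *Let $b=1$ and $A=I$. Assume (S1), (S3) and $|K|>0$. For every $\theta\in(0,\pi/2)$ there are $c,C,r_0>0$ such that*

$$
c\,r^n\le N_\theta(r)\le N(r)\le C\,r^n,\qquad r\ge r_0 .
\tag{1.2}
$$

**Remark.** The closure of a nontrivial one-parameter group of rotations contains a circle. Hence the theorem covers the Dirichlet problem for every compact set of positive measure that is invariant under such a group. In $\mathbb R^3$ it covers solid tori, cups, cones, two unequal balls and all other solids of revolution. If $\Omega$ is connected, there are no nonzero real resonances, so all those counted in (1.2) lie in $\operatorname{Im}\lambda<0$.

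Theorem 1.1 follows from a statement about each angular momentum separately. Let

$$
U_\alpha u=u\circ\mathcal R_\alpha,\qquad
\Pi_m=\frac1\pi\int_{-\pi}^{\pi}\cos(m\alpha)\,U_\alpha\,d\alpha,\quad m\ge1 .
$$

Thus $\Pi_m$ is the orthogonal projection onto the angular momenta $\pm m$. We call the poles of $R(\lambda)\Pi_m$ the *resonances of angular momentum $\pm m$*.

Let $g=bA^{-1}$ be the acoustic metric. Put $\ell(x)=|Gx|_{g(x)}$ and $\ell_0(x)=|Gx|$. For $z>0$ define

$$
W(z)=\kappa_n\left[\int_{\Omega\cap B}\big(z^2-\ell^{-2}\big)_+^{\frac{n-1}2}\,\frac{\sqrt{\det g}}{\ell}\,dx-\int_B\big(z^2-\ell_0^{-2}\big)_+^{\frac{n-1}2}\,\frac{dx}{\ell_0}\right].
\tag{1.3}
$$

Here $\kappa_n=2\omega_{n-1}(2\pi)^{-n}$, and $\omega_d$ is the volume of the unit ball of $\mathbb R^d$. Since $\ell$ and $\ell_0$ are bounded on $B$, the function $W$ vanishes near $0$.

**Theorem 1.2.** *Assume (S1)–(S3) and $W\not\equiv0$. Let $z_0=\inf\{z:W(z)\ne0\}>0$. Let $N^{(m)}(\varepsilon)$ be the number of resonances of angular momentum $\pm m$ in the disc $|\lambda-mz_0|<\varepsilon m$. Then*

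$$
\liminf_{m\to\infty}\ m^{1-n}N^{(m)}(\varepsilon)>0\qquad\text{for every }\varepsilon\in(0,z_0).
$$

*For an obstacle with $|K|>0$ one has $W\not\equiv0$ and $1/z_0=\operatorname{ess\,sup}_K|Gx|$.*

For a solid of revolution, $1/z_0$ is the radius of the widest parallel.

**Corollary 1.3.** *Assume (S1)–(S3). Then (1.2) holds whenever $W\not\equiv0$, and in particular whenever the relative volume*

$$
\mathcal V=\int_{\Omega\cap B}\sqrt{\det g}\,dx-|B|
$$

*is nonzero.*

For example, (1.2) holds for every homogeneous penetrable Lipschitz body of revolution whose sound speed differs from the exterior one. The body may be faster or slower.

For regular solids we also estimate the dependence on $\theta$.

**Theorem 1.4.** *In Theorem 1.1, let $\mathcal R_\alpha$ be the rotation of the $(x_1,x_2)$-plane, and let $K$ be the closure of an open set with $C^2$ boundary. For every $\eta>0$ there are $c,\theta_0>0$ such that*

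$$
\liminf_{r\to\infty}\ r^{-n}N_\theta(r)\ge c\,\theta^{\,n-\frac12+\eta},\qquad 0<\theta<\theta_0 .
$$

We now explain the proof. The scattering phase has leading term $\text{const}\cdot\mathcal V\lambda^n$. In odd dimensions this is a polynomial, so it could come from a factor $e^{ic\lambda^n}$ of the scattering determinant, which has no poles. This is why the volume alone does not force resonances.

The symmetry splits the determinant into factors, one for each $m$. At frequency $\lambda=mz$, the phase of the $m$-th factor is asymptotic to $m^{n-1}W(z)$. Because of the centrifugal barrier, $W$ vanishes on $(0,z_0]$, so it is not analytic at $z_0$. On the other hand, the $m$-th factor involves only $O(m^{n-2})$ effective channels, and its logarithm is bounded above by $O(m^{n-1})$. If it had only $o(m^{n-1})$ poles near $mz_0$, its rescaled phase would have an analytic limit. Summing over $m$ gives $r^n$.

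The principle that an analytic singularity of a phase-space volume produces many resonances is due to Sjöstrand [18], for semiclassical Schrödinger operators. The determinant estimate and the local factorization below are modelled on Petkov and Zworski [17]. Weyl asymptotics along a ray of representations were studied by Guillemin and Uribe [12]. The step taken here is to use $1/m$ as the semiclassical parameter of a fixed scatterer, with all bounds at the reduced order $m^{n-1}$. The required singularity is then present for every shape.

The symmetry is essential to this argument, and we do not settle the problem for obstacles without symmetry. Nor do we treat potentials or obstacles of zero volume, for which the leading term $W$ vanishes.

Section 2 proves an abstract counting theorem. Section 3 verifies its assumptions for the factors of the scattering determinant. Section 4 deduces the results above. The Appendix contains the heat kernel estimates.

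**Notations.** $C$ and $c$ denote positive constants that may change from line to line. $D(z,\varepsilon)$ is an open disc, and $h^-=\max(-h,0)$. The trace norm is $\|\cdot\|_1$ and the Hilbert–Schmidt norm is $\|\cdot\|_2$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$.

## 2. An abstract counting theorem

For each $m\ge1$, let $s_m$ be meromorphic in $\{\operatorname{Re}z>0\}$. Let $\Lambda_m$ be a locally finite subset of $(0,\infty)$ with multiplicities, and let $q_m>0$. We assume the following.

**(A1)** $s_m$ has no poles in $\{\operatorname{Im}z\ge0\}$, and $s_m(z)\overline{s_m(\bar z)}=1$.

**(A2)** There is $p\ge0$ such that, on each compact subset of $\{\operatorname{Re}z>0\}$ and uniformly in $m$,

$$
\log|s_m(z)|\le Cq_m\Big(1+\log^+\frac1{\operatorname{Im}z}\Big)^p,\qquad\operatorname{Im}z>0 .
$$

**(A3)** There is a real, locally Lipschitz function $W$ such that, for all $f\in C_c^\infty(0,\infty)$,

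$$
\lim_{m\to\infty}\frac1{q_m}\left[\frac1{2\pi i}\int f\,\frac{s_m'}{s_m}\,dx+\sum_{x\in\Lambda_m}f(x)\right]=\int f\,W'\,dx .
$$

Fix $z_0>0$. For $0<\varepsilon<z_0$, let $n_m(\varepsilon)$ be the total number of poles of $s_m$ and points of $\Lambda_m$ in $D(z_0,\varepsilon)$. Put

$$
\mu(\varepsilon)=\liminf_{m\to\infty}\ n_m(\varepsilon)/q_m .
$$

The first lemma is a variant of the classical coefficient bound for typically real functions.

**Lemma 2.1.** *Let $x\in\mathbb R$. Let $\varphi$ be holomorphic near $\overline{D(x,r)}$ and real on the real axis. For $|z-x|\le r/2$,*

$$
|\varphi'(z)|\le12\left(\varphi'(x)+\frac4{\pi r}\int_0^\pi(\operatorname{Im}\varphi)^-(x+re^{i\vartheta})\,d\vartheta\right).
$$

*Proof.* Write $\varphi=\sum a_k(z-x)^k$ with $a_k\in\mathbb R$. Then

$$
h(\vartheta):=\operatorname{Im}\varphi(x+re^{i\vartheta})=\sum_{k\ge1}a_kr^k\sin k\vartheta .
$$

On $[0,\pi]$ we have $|\sin k\vartheta|\le k\sin\vartheta$, and $|h|=h+2h^-$. Therefore

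$$
|a_k|r^k\le\frac{2k}\pi\int_0^\pi|h|\sin\vartheta\,d\vartheta\le k\Big(a_1r+\frac4\pi\int_0^\pi h^-\,d\vartheta\Big).
$$

Insert this in the series for $\varphi'$ and use $\sum_{k\ge1}k^22^{1-k}=12$. ∎

The next lemma says that $W'$ differs from an analytic function by at most the density of poles.

**Lemma 2.2.** *Assume (A1)–(A3). Let $0<\varepsilon\le\min(1,z_0/2)$ and $\mu(\varepsilon)\le1$. There is a holomorphic function $F$ on $D(z_0,\varepsilon/8)$ such that*

$$
|F|\le C\varepsilon^{-2},\qquad\int_{|x-z_0|<\varepsilon/8}|W'-F|\,dx\le\mu(\varepsilon).
\tag{2.1}
$$

*The constant $C$ does not depend on $\varepsilon$.*

*Proof.* Write $D=D(z_0,\varepsilon)$ and $D_+=D\cap\{\operatorname{Im}z>0\}$. Pass to a subsequence along which $n_m(\varepsilon)/q_m\to\mu(\varepsilon)$ and $n_m(\varepsilon)\le2q_m$.

**Step 1: removing the poles.** Let

$$
\beta_m(z)=\prod_a\frac{z-\bar a}{z-a},
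$$

where $a$ runs over the poles of $s_m$ in $D$, with multiplicity. By (A1), the zeros of $s_m$ in $D$ are exactly the points $\bar a$. So $s_m/\beta_m$ is holomorphic and zero-free in $D$, and has modulus one on $D\cap\mathbb R$. Hence

$$
s_m=\beta_m\,e^{2\pi iq_m\varphi_m},
$$

with $\varphi_m$ holomorphic in $D$ and real on $D\cap\mathbb R$. On $D_+$,

$$
2\pi q_m(\operatorname{Im}\varphi_m)^-\le\log^+|s_m|+\big|\log|\beta_m|\big| .
$$

By scaling, each factor of $\beta_m$ contributes at most $C\varepsilon^2$ to the area integral of $|\log|\beta_m||$ over $D$. The bound in (A2) is integrable in $\operatorname{Im}z$ over $(0,1)$. Thus

$$
\iint_{D_+}(\operatorname{Im}\varphi_m)^-\le C\varepsilon .
\tag{2.2}
$$

**Step 2: the phase on the real axis.** Let

$$
d\nu_m=\frac1{q_m}\left(\sum_a\frac{|\operatorname{Im}a|}{\pi|x-a|^2}\,dx+\sum_{y\in\Lambda_m\cap D}\delta_y\right).
$$

This is a positive measure of total mass $n_m(\varepsilon)/q_m$. Its first term is $(2\pi iq_m)^{-1}(\beta_m'/\beta_m)\,dx$. Hence (A3) gives

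$$
\int f\varphi_m'\,dx+\int f\,d\nu_m\longrightarrow\int fW'\,dx,\qquad f\in C_c^\infty(D\cap\mathbb R).
\tag{2.3}
$$

Take $f\ge0$ with $\int f=1$, supported in $|x-z_0|<\varepsilon/16$. Since $\nu_m\ge0$, for large $m$ there is a real point $x_m$ with

$$
|x_m-z_0|<\varepsilon/16,\qquad\varphi_m'(x_m)\le1+\|W'\|_{L^\infty(z_0/2,\,3z_0/2)} .
\tag{2.4}
$$

**Step 3: compactness.** By (2.2) and polar coordinates centred at $x_m$, there is $r\in(\varepsilon/2,3\varepsilon/4)$ with

$$
\int_0^\pi(\operatorname{Im}\varphi_m)^-(x_m+re^{i\vartheta})\,d\vartheta\le C/\varepsilon .
$$

Lemma 2.1 and (2.4) give $|\varphi_m'|\le C\varepsilon^{-2}$ on $D(x_m,\varepsilon/4)$, which contains $D(z_0,\varepsilon/8)$. By Montel's theorem, a subsequence of $\varphi_m'$ converges locally uniformly on $D(z_0,\varepsilon/8)$ to a function $F$ with the same bound.

For test functions supported in $|x-z_0|<\varepsilon/8$, (2.3) now gives

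$$
\Big|\int f\,(W'-F)\,dx\Big|\le\mu(\varepsilon)\sup|f| .
$$

This proves (2.1). ∎

**Theorem 2.3.** *Assume (A1)–(A3) and $W=0$ on $(0,z_0]$.*

1. *If $W$ does not vanish identically in any neighbourhood of $z_0$, then $\mu(\varepsilon)>0$ for every $\varepsilon\in(0,z_0)$.*
2. *Suppose $|W(z_0+\delta)|\ge c\,\delta^a$ for some $a>0$ and all small $\delta>0$. Then for every $\eta>0$ there is $c_\eta>0$ such that $\mu(\varepsilon)\ge c_\eta\,\varepsilon^{a+\eta}$ for all small $\varepsilon$.*

*Proof.* (1) Since $\mu$ is nondecreasing, we may take $\varepsilon\le\min(1,z_0/2)$. Suppose $\mu(\varepsilon)=0$. By Lemma 2.2, $W'=F$ almost everywhere near $z_0$. The holomorphic function $F$ vanishes to the left of $z_0$, so it vanishes identically. Then $W=0$ near $z_0$, a contradiction.

(2) We may assume $\mu(\varepsilon)\le1$. Let $F$ be given by Lemma 2.2, and let $T$ be its Taylor polynomial of degree $k-1$ at $z_0$. For $|x-z_0|\le\delta\le\varepsilon/16$, Cauchy's estimates give

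$$
|F-T|\le C_k\,\varepsilon^{-2}(\delta/\varepsilon)^k .
$$

By scaling and the equivalence of norms on polynomials of degree less than $k$,

$$
\int_{z_0}^{z_0+\delta}|T|\,dx\le C_k\int_{z_0-\delta}^{z_0}|T|\,dx .
$$

Since $W'=0$ to the left of $z_0$, (2.1) gives $\int_{z_0-\delta}^{z_0}|F|\,dx\le\mu(\varepsilon)$. Combining these three estimates,

$$
c\,\delta^a\le|W(z_0+\delta)|\le\mu(\varepsilon)+\int_{z_0}^{z_0+\delta}|F|\,dx\le C_k\Big(\mu(\varepsilon)+\varepsilon^{-2}(\delta/\varepsilon)^k\Big).
$$

Take $\delta=\varepsilon^{1+\eta/a}$, and fix $k$ with $k\eta/a-2>a+\eta$. For small $\varepsilon$ the last term is absorbed in the left-hand side. ∎

## 3. The scattering determinant at large angular momentum

Throughout this section we assume (S1)–(S3). Choose orthogonal coordinates $x=(\zeta_1,\dots,\zeta_k,x')\in\mathbb C^k\times\mathbb R^{n-2k}$ in which

$$
\mathcal R_\alpha x=(e^{ia_1\alpha}\zeta_1,\dots,e^{ia_k\alpha}\zeta_k,x').
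$$

The $a_j$ are positive integers with greatest common divisor $1$. Since $n$ is odd, the last coordinate $x_n$ belongs to $x'$.

We have $\ell_0\ge|\zeta_1|$ and $\ell\ge c|\zeta_1|$, and $|\zeta_1|^{-1}$ is locally integrable. So the function $W$ of (1.3) is locally Lipschitz, with $|W'(z)|\le Cz^{n-2}$.

### 3.1. Reduction to one angular momentum

We use black box scattering as in [19] and [9, Chapter 4]. Let $Q\ge0$ be a black box Hamiltonian in odd dimension $n\ge3$ that equals $-\Delta$ outside $B$. Suppose that $Q$ commutes with complex conjugation, and that its reference operator on a torus has $O(\lambda^n)$ eigenvalues below $\lambda^2$. Let $R_Q$ be its resolvent and $S_Q$ its scattering matrix. Let $P_0=-\Delta$ on $\mathbb R^n$. We need the following known facts.

**(F1)** $Q$ has at most $Cr^n$ resonances of modulus at most $r$, for $r\ge1$ [19, 23].

**(F2)** There are radial functions $\chi_1,\chi_2\in C_c^\infty(B(0,R_1))$, equal to $1$ near $\overline B$ and independent of $Q$, such that

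$$
S_Q(\lambda)=I+c_n\lambda^{n-2}\,\mathcal F(\lambda)\,[\Delta,\chi_1]\,R_Q(\lambda)\,[\Delta,\chi_2]\,\mathcal F(\bar\lambda)^*
\quad\text{on }L^2(\mathbb S^{n-1}).
$$

Here $\mathcal F(\lambda)u(\omega)=\int_{R_0<|x|<R_1}e^{-i\lambda x\cdot\omega}u(x)\,dx$. See [9, §4.4] and [17].

**(F3)** The function $s=\det S_Q$ is meromorphic, and $s(\lambda)\overline{s(\bar\lambda)}=1$. In $\operatorname{Re}\lambda>0$ its poles are exactly the resonances with $\operatorname{Im}\lambda<0$, with the same multiplicities. A number $\lambda>0$ is a resonance exactly when $\lambda^2$ is an eigenvalue, again with the same multiplicity [9, §§4.2–4.4].

**(F4)** The Birman–Krein formula holds [3, 17]: for $f\in C_c^\infty(0,\infty)$,

$$
\operatorname{tr}\Big(f(\sqrt Q)-f(\sqrt{P_0})\Big)=\frac1{2\pi i}\int_0^\infty f\,\frac{s'}s\,d\lambda+\sum_{\lambda^2\in\operatorname{spec}_{\rm pp}Q,\ \lambda>0}f(\lambda).
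$$

The left-hand side means the difference of the traces of the two interior blocks, plus the trace of the difference of the two exterior blocks.

The operator $P$ is such a Hamiltonian. The required compactness and eigenvalue bound follow from the min–max principle. One extends functions by zero in the Dirichlet case, and uses an $H^1$ extension operator in the Lipschitz case.

Now let $P_m$ act as $P$ on the angular momenta $\pm m$ and as $P_0$ on all the others:

$$
P_m=P\,\Pi_m\oplus P_0(I-\Pi_m)\quad\text{on}\quad\Pi_mL^2(\Omega,b\,dx)\oplus(I-\Pi_m)L^2(\mathbb R^n).
$$

The projection $\Pi_m$ commutes with radial cutoffs, with $\Delta$ and with complex conjugation. Hence $P_m$ is again a Hamiltonian of the above type. The free resolvent is entire, so the resonances of $P_m$ are the resonances of $P$ of angular momentum $\pm m$. Applying (F2) to $P_m$, $P$ and $P_0$ gives

$$
S_{P_m}(\lambda)=I+\Pi_m\big(S_P(\lambda)-I\big),
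\tag{3.1}
$$

where $\Pi_m$ now acts on the sphere.

We shall apply Section 2 with

$$
s_m(z)=\det S_{P_m}(mz),\qquad\Lambda_m=\{z>0:\ (mz)^2\in\operatorname{spec}_{\rm pp}P_m\},\qquad q_m=m^{n-1}.
\tag{3.2}
$$

Assumption (A1) is part of (F3). It remains to check (A2) and (A3).

### 3.2. The upper bound

**Lemma 3.1.** *The functions (3.2) satisfy (A2) with $p=n-1$.*

*Proof.* We first count channels. Let $\mathcal P_l$ be the space of restrictions to $\mathbb S^{n-1}$ of polynomials of degree at most $l$. Using $|x|^2=1$, we can span it by monomials in $\zeta_j,\bar\zeta_j,x'$ of degree at most $l$ in which $x_n$ has exponent $0$ or $1$.

Each such monomial has a definite angular momentum. If this is $m$ or $-m$, the exponent of $\zeta_1$ is determined by the sign and the other exponents. Therefore

$$
\dim\Pi_m\mathcal P_l\le d_l:=4(l+1)^{n-2}.
\tag{3.3}
$$

Let $\lambda=mz$, where $z$ lies in a compact subset of $\{\operatorname{Re}z>0\}$ and $\operatorname{Im}z>0$. Let $\mathcal D$ be the form domain of $P$. By the spectral theorem,

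$$
\|R(\lambda)\|_{\mathcal D^*\to\mathcal D}\le\sup_{E\ge0}\frac{1+E}{|E-\lambda^2|}\le1+\frac{1+|\lambda|^2}{|\operatorname{Im}\lambda^2|}\le\frac C{\operatorname{Im}z}.
$$

The commutators in (F2) are bounded $L^2\to\mathcal D^*$ and $\mathcal D\to L^2$. Also $\|\mathcal F(\lambda)\|+\|\mathcal F(\bar\lambda)\|\le Ce^{R_1|\lambda|}$.

By (3.1) we can therefore write $T:=S_{P_m}(\lambda)-I=\Pi_m\mathcal F(\lambda)T_1$, where

$$
\|T\|+\|T_1\|\le e^L,\qquad L=\Big\lceil C_1\Big(m+\log^+\frac1{\operatorname{Im}z}\Big)\Big\rceil .
$$

We take $C_1$ so large that also $L\ge e^2R_1|\lambda|$.

For $l\ge L$, replace $e^{-i\lambda x\cdot\omega}$ in $\mathcal F(\lambda)$ by its Taylor polynomial of degree $l$. The resulting operator has range in $\mathcal P_l$. The error in the kernel is at most

$$
\sum_{j>l}\big(eR_1|\lambda|/j\big)^j\le e^{-l}.
$$

By (3.3), the singular values of $T$ satisfy $\sigma_j(T)\le Ce^{L-l}$ for $j>d_l$. Weyl's inequality [11] now gives

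$$
\log|s_m(z)|\le\sum_j\log\big(1+\sigma_j(T)\big)\le d_L\log(1+e^L)+C\sum_{l\ge L}d_{l+1}e^{L-l}\le CL^{n-1}.
$$

This is (A2). ∎

### 3.3. The limit of the phase

We embed $L^2(\Omega,b\,dx)$ isometrically in $L^2(\mathbb R^n)$ by multiplying by $\sqrt b$ and extending by zero. Let $H_t$ be the operator on $L^2(\mathbb R^n)$ that equals $e^{-tP}$ on this subspace and $0$ on its orthogonal complement.

Let $k_t(x,y)$ be its kernel, which vanishes when $x$ or $y$ is in $K$. Write $H_t^0$ and $k_t^0$ for the free semigroup and kernel, and put

$$
D_t=H_t-H_t^0,\qquad d_t=k_t-k_t^0 .
$$

For $0<t\le1$, the Appendix gives

$$
0\le k_t(x,y)\le Ct^{-n/2}e^{-c|x-y|^2/t},
\tag{3.4}
$$

$$
|d_t(x,y)|\le Ct^{-n/2}e^{-c\left(|x-y|^2+(|y|-R_0)_+^2\right)/t}.
\tag{3.5}
$$

It also gives, for $y\in\Omega'$ and locally uniformly in $v\in\mathbb R^n$,

$$
\lim_{t\to0}\,(4\pi t)^{n/2}\,k_t(y+\sqrt t\,v,\,y)=\sqrt{\det g(y)}\ e^{-|v|_{g(y)}^2/4}.
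\tag{3.6}
$$

Averaging over rotations gains a factor $\sqrt t$. Indeed $|\mathcal R_\alpha x-x|\ge|\zeta_1|\,|e^{ia_1\alpha}-1|$, so

$$
\int_{-\pi}^\pi e^{-c|\mathcal R_\alpha x-x|^2/t}\,d\alpha\le\frac{C\sqrt t}{|\zeta_1|}.
\tag{3.7}
$$

**Lemma 3.2.** *For $0<t\le1$ and $m\ge1$,*

$$
\|\Pi_mD_t\|_1\le Ct^{-(n-1)/2},
\tag{3.8}
$$

$$
\operatorname{tr}(\Pi_mD_t)=\frac1\pi\int_{\mathbb R^n}\int_{-\pi}^\pi\cos(m\alpha)\,d_t(\mathcal R_\alpha x,x)\,d\alpha\,dx .
\tag{3.9}
$$

*Proof.* With $w=\langle x\rangle^n$, the semigroup property gives

$$
D_t=(D_{t/2}\,w)(w^{-1}H_{t/2})+(H^0_{t/2}\,w^{-1})(wD_{t/2}).
\tag{3.10}
$$

Let $T$ be any of these four factors. It commutes with $U_\alpha$. By (3.4), (3.5) and Peetre's inequality, its kernel satisfies

$$
|T(y,x)|\le Ct^{-n/2}e^{-c|x-y|^2/t}\langle x\rangle^{-n}.
$$

In particular $T$ is Hilbert–Schmidt. Convolving the Gaussians and using (3.7),

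$$
\begin{aligned}
\|\Pi_mT\|_2^2=\operatorname{tr}(\Pi_mT^*T)
&\le\frac1\pi\int_{-\pi}^\pi\iint|T(y,\mathcal R_\alpha x)|\,|T(y,x)|\,dy\,dx\,d\alpha\\
&\le Ct^{-(n-1)/2}\int\frac{\langle x\rangle^{-2n}}{|\zeta_1|}\,dx .
\end{aligned}
$$

The last integral is finite. Inserting $\Pi_m$ in each factor of (3.10) proves (3.8).

The trace of a product of Hilbert–Schmidt operators $X,Y$ is $\iint X(x,y)Y(y,x)\,dy\,dx$. Apply this to (3.10) multiplied by $U_\alpha$, and use the semigroup identity for the kernels. The result is

$$
\operatorname{tr}(U_\alpha D_t)=\int d_t(\mathcal R_\alpha x,x)\,dx .
$$

Integrating in $\alpha$ gives (3.9). ∎

**Lemma 3.3.** *For every $\tau>0$,*

$$
\lim_{m\to\infty}m^{1-n}\operatorname{tr}\big(\Pi_mD_{\tau/m^2}\big)=\int_0^\infty e^{-\tau z^2}W'(z)\,dz .
$$

*Proof.* Put $t=\tau/m^2$. By (3.5) and (3.7), the inner integral in (3.9), multiplied by $m^{1-n}$, is at most

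$$
C_\tau\,|\zeta_1|^{-1}e^{-c(|x|-R_0)_+^2}
$$

in absolute value. This function is integrable, so it suffices to find the limit for almost every $x$.

Let $x\in\Omega'$ have all $\zeta_j\ne0$. Since the $a_j$ have greatest common divisor $1$, we have $|\mathcal R_\alpha x-x|\ge c(x)|\alpha|$ for $|\alpha|\le\pi$.

Substitute $\alpha=\beta/m$. Then $(\mathcal R_{\beta/m}x-x)/\sqrt t\to\beta\,Gx/\sqrt\tau$. By (3.4), (3.6) and dominated convergence in $\beta$,

$$
\begin{aligned}
\frac{m^{1-n}}\pi\int_{-\pi}^\pi\cos(m\alpha)\,k_t(\mathcal R_\alpha x,x)\,d\alpha
&\longrightarrow\frac{\sqrt{\det g}}{\pi(4\pi\tau)^{n/2}}\int_{\mathbb R}\cos\beta\ e^{-\ell^2\beta^2/4\tau}\,d\beta\\
&=\frac{e^{-\tau/\ell^2}}{\pi(4\pi\tau)^{(n-1)/2}}\,\frac{\sqrt{\det g}}\ell .
\end{aligned}
$$

For $x\in K$ the left-hand side is zero. For $k_t^0$ the same limit holds almost everywhere, with $g=I$ and $\ell=\ell_0$. The two limits cancel outside $B$.

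Finally,

$$
\kappa_n\int_0^\infty e^{-\tau z^2}\,\partial_z\big(z^2-\ell^{-2}\big)_+^{\frac{n-1}2}\,dz=\frac{e^{-\tau/\ell^2}}{\pi(4\pi\tau)^{(n-1)/2}} .
$$

Integrating in $x$ and comparing with (1.3) proves the lemma. ∎

**Lemma 3.4.** *The data (3.2) satisfy (A3), with $W$ given by (1.3).*

*Proof.* Let $X_m=\Pi_mH_{1/m^2}$ and $Y_m=\Pi_mH^0_{1/m^2}$. These are self-adjoint operators on $L^2(\mathbb R^n)$ with spectra in $[0,1]$. For $\psi\in C^2[0,1]$ with $\psi(0)=0$, define

$$
I_m(\psi)=m^{1-n}\operatorname{tr}\big(\psi(X_m)-\psi(Y_m)\big),\qquad I(\psi)=\int_0^\infty\psi(e^{-z^2})\,W'(z)\,dz .
$$

Extend $\psi$ to a $C^2$ function supported in $[-1,2]$, with comparable norm. Duhamel's formula gives

$$
\|e^{i\xi X_m}-e^{i\xi Y_m}\|_1\le|\xi|\,\|X_m-Y_m\|_1 .
$$

Also $\int|\xi\,\hat\psi(\xi)|\,d\xi\le C\|\psi\|_{C^2}$. By Fourier inversion and (3.8), the operator $\psi(X_m)-\psi(Y_m)$ is trace class and

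$$
|I_m(\psi)|\le C\|\psi\|_{C^2},
$$

uniformly in $m$. The same bound holds for $I$, because $|\psi(e^{-z^2})|\le\|\psi'\|_\infty e^{-z^2}$.

By Lemma 3.3, $I_m(\psi)\to I(\psi)$ for $\psi(u)=u^j$, $j\ge1$. These functions span a dense subspace of $\{\psi\in C^2[0,1]:\psi(0)=0\}$. Hence $I_m(\psi)\to I(\psi)$ for all such $\psi$.

Given $f\in C_c^\infty(0,\infty)$, take $\psi(u)=f(\sqrt{-\log u})$. The operators $P_m$ and $P_0$ agree on the range of $I-\Pi_m$, so

$$
I_m(\psi)=m^{1-n}\operatorname{tr}\Big(f(\sqrt{P_m}/m)-f(\sqrt{P_0}/m)\Big),\qquad I(\psi)=\int fW'\,dz .
$$

By (F4) for $Q=P_m$ and the substitution $\lambda=mz$, the convergence $I_m(\psi)\to I(\psi)$ is exactly (A3). ∎

## 4. The lower bounds

*Proof of Theorem 1.2.* By (F3), the number $n_m(\varepsilon)$ of Section 2 equals $N^{(m)}(\varepsilon)$. Assumptions (A1)–(A3) hold by (F3), Lemma 3.1 and Lemma 3.4.

By the definition of $z_0$, the continuous function $W$ vanishes on $(0,z_0]$ but not in any neighbourhood of $z_0$. Theorem 2.3(1) gives the first assertion.

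For an obstacle, (1.3) reduces to

$$
W(z)=-\kappa_n\int_K\big(z^2-\ell_0^{-2}\big)_+^{\frac{n-1}2}\,\frac{dx}{\ell_0}.
\tag{4.1}
$$

This is nonzero exactly when $\{x\in K:\ell_0(x)>1/z\}$ has positive measure. That gives the second assertion. ∎

*Proof of Corollary 1.3.* The upper bound is (F1).

Suppose $W\not\equiv0$, and put $\varepsilon=z_0\sin\theta$. The disc $|\lambda-mz_0|<\varepsilon m$ lies in the set $\{|\arg\lambda|\le\theta,\ |\lambda|\le2mz_0\}$.

The residue of $R(\lambda)$ at a resonance has finite rank and commutes with all $U_\alpha$. So its rank is the sum of the ranks of its parts of angular momentum $0,\pm1,\pm2,\dots$. Hence

$$
N_\theta(r)\ge\sum_{1\le m\le r/(2z_0)}N^{(m)}(\varepsilon).
$$

Summing the asymptotic lower bound for $N^{(m)}(\varepsilon)$ gives

$$
\liminf_{r\to\infty}\ r^{-n}N_\theta(r)\ge\frac{\mu(z_0\sin\theta)}{n\,(2z_0)^n}.
\tag{4.2}
$$

The right-hand side is positive by Theorem 1.2. This proves (1.2).

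It remains to relate $W$ to $\mathcal V$. For every $\ell>0$, the substitution $u=1/(z\ell)$ gives

$$
\int_0^\infty\big(z^2-\ell^{-2}\big)_+^{\frac{n-1}2}\,\frac{dz}{\ell\,z^{n+1}}=\int_0^1(1-u^2)^{\frac{n-1}2}\,du=\frac{\omega_n}{2\omega_{n-1}} .
$$

Therefore

$$
\int_0^\infty W(z)\,z^{-n-1}\,dz=(2\pi)^{-n}\omega_n\,\mathcal V .
$$

Thus $\mathcal V\ne0$ implies $W\not\equiv0$. ∎

*Proof of Theorem 1.1.* Assumption (S2) holds with $\Omega'=\Omega$, and $\mathcal V=-|K|\ne0$. Apply Corollary 1.3. ∎

*Proof of Theorem 1.4.* Here $\ell_0=(x_1^2+x_2^2)^{1/2}$. Let $\rho=\max_K\ell_0=1/z_0$.

At a point of $K$ where $\ell_0=\rho$, the $C^2$ boundary has an interior tangent ball. The meridian half-space through this point cuts the ball in an $(n-1)$-dimensional ball tangent to $\{\ell_0=\rho\}$. Its cap $\{\ell_0\ge\rho-h\}$ has $(n-1)$-dimensional volume at least $ch^{n/2}$. Rotating the cap, we obtain for small $h$

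$$
\big|\{x\in K:\ \ell_0\ge\rho-h\}\big|\ge c\,h^{n/2}.
$$

Take $h=c_1\delta$ with $c_1$ small. On this set, $(z_0+\delta)^2-\ell_0^{-2}\ge c\,\delta$. So (4.1) gives

$$
|W(z_0+\delta)|\ge c\,\delta^{\frac{n-1}2+\frac n2}=c\,\delta^{\,n-\frac12}.
$$

Theorem 2.3(2) with $a=n-\frac12$, together with (4.2), completes the proof. ∎

## Appendix

We justify the heat kernel bounds (3.4)–(3.6). The symmetry (S3) is not used here.

### Part I: Gaussian bounds

Under (S1) and (S2), $e^{-tP}$ has a nonnegative kernel $p_t(x,y)$ with respect to $b\,dy$. It is continuous on $\Omega\times\Omega$ and satisfies

$$
p_t(x,y)\le Ct^{-n/2}e^{-c|x-y|^2/t},\qquad 0<t\le1 .
$$

This is the standard Gaussian bound for uniformly elliptic operators. It holds with Dirichlet conditions on any open set, and with Neumann conditions on a domain with the $H^1$ extension property. See [7, Chapter 3] and [16, Chapter 6]. For $\gamma\ge0$, the Robin kernel is dominated by the Neumann kernel [16, Chapter 4].

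Since $k_t(x,y)=\sqrt{b(x)}\,p_t(x,y)\sqrt{b(y)}$, this gives (3.4).

### Part II: Locality

The following is a form of Kac's principle of not feeling the boundary [13].

**Lemma A.1.** *Let $P$ and $\tilde P$ satisfy (S1) and (S2). Suppose that the ball $B(y,d)$ lies in both domains, and that the coefficients are smooth and equal there. Then, for $0<t\le1$ and all $x$,*

$$
|k_t(x,y)-\tilde k_t(x,y)|\le Ct^{-n/2}e^{-c(|x-y|^2+d^2)/t},
$$

*with constants independent of $y$ and $d$.*

*Proof.* If $d^2\le t$ or $|x-y|\ge d/2$, the claim follows from (3.4) for both kernels. So assume $d^2>t$ and $|x-y|<d/2$.

For $\phi\in C_c^\infty(B(y,d/4))$, let $v(s)=e^{-sP}\phi-e^{-s\tilde P}\phi$. This function is smooth on $[0,t]\times\overline{B(y,d/2)}$. It solves $b\,v_s=\nabla\cdot(A\nabla v)$ there and vanishes at $s=0$.

On the lateral boundary, the Gaussian bound gives

$$
|v|\le C\|\phi\|_{L^1}\sup_{0<s\le t}s^{-n/2}e^{-cd^2/s}\le C\|\phi\|_{L^1}\,t^{-n/2}e^{-cd^2/(2t)} .
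$$

By the maximum principle the same bound holds inside. Let $\phi$ tend to the Dirac mass at $y$, and use $|x-y|\le d$. ∎

Taking $\tilde P=P_0$ and $d=(|y|-R_0)_+$ gives (3.5).

For (3.6), let $y\in\Omega'$. Choose $\tilde P$ on $\mathbb R^n$ with smooth coefficients that agree with those of $P$ near $y$. For $\tilde k_t$, the limit (3.6) is the leading term of the classical Levi parametrix [10, Chapter 1]. By Lemma A.1, $t^{n/2}(k_t-\tilde k_t)(\cdot,y)\to0$ uniformly as $t\to0$. This proves (3.6).

## References

1. J. T. Beale, Purely imaginary scattering frequencies for exterior domains, *Duke Math. J.* (1974).
2. F. Cardoso, G. Popov and G. Vodev, Asymptotics of the number of resonances in the transmission problem, *Comm. Partial Differential Equations* 26 (2001).
3. T. Christiansen, Spectral asymptotics for compactly supported perturbations of the Laplacian on $\mathbb R^n$, *Comm. Partial Differential Equations* 23 (1998).
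4. T. Christiansen, Lower bounds for resonance counting functions for obstacle scattering in even dimensions, *Amer. J. Math.* 139 (2017); arXiv:1409.7608.
5. T. Christiansen and P. D. Hislop, The resonance counting function for Schrödinger operators with generic potentials, *Math. Res. Lett.* 12 (2005).
6. T. Cunningham, Schrödinger operators with generic potentials achieve maximal resonance density, arXiv:2606.09358 (2026).
7. E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge University Press, 1989.
8. T.-C. Dinh and D.-V. Vu, Asymptotic number of scattering resonances for generic Schrödinger operators, *Comm. Math. Phys.* 326 (2014).
9. S. Dyatlov and M. Zworski, *Mathematical Theory of Scattering Resonances*, Grad. Stud. Math. 200, AMS, 2019.
10. A. Friedman, *Partial Differential Equations of Parabolic Type*, Prentice-Hall, 1964.
11. I. C. Gohberg and M. G. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, AMS, 1969.
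12. V. Guillemin and A. Uribe, Reduction and the trace formula, *J. Differential Geom.* 32 (1990).
13. M. Kac, Can one hear the shape of a drum?, *Amer. Math. Monthly* 73 (1966).
14. P. D. Lax and R. S. Phillips, Decaying modes for the wave equation in the exterior of an obstacle, *Comm. Pure Appl. Math.* 22 (1969).
15. R. B. Melrose, Polynomial bound on the distribution of poles in scattering by an obstacle, *Journées Équations aux Dérivées Partielles*, Saint-Jean-de-Monts, 1984.
16. E. M. Ouhabaz, *Analysis of Heat Equations on Domains*, Princeton University Press, 2005.
17. V. Petkov and M. Zworski, Semi-classical estimates on the scattering determinant, *Ann. Henri Poincaré* 2 (2001).
18. J. Sjöstrand, A trace formula for resonances and application to semi-classical Schrödinger operators, *Séminaire Équations aux Dérivées Partielles*, École Polytechnique, 1996–1997.
19. J. Sjöstrand and M. Zworski, Complex scaling and the distribution of scattering poles, *J. Amer. Math. Soc.* 4 (1991).
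20. J. Sjöstrand and M. Zworski, Asymptotic distribution of resonances for convex obstacles, *Acta Math.* 183 (1999).
21. P. Stefanov, Quasimodes and resonances: sharp lower bounds, *Duke Math. J.* 99 (1999).
22. P. Stefanov, Sharp upper bounds on the number of the scattering poles, *J. Funct. Anal.* 231 (2006); arXiv:math/0412536.
23. G. Vodev, Sharp bounds on the number of scattering poles for perturbations of the Laplacian, *Comm. Math. Phys.* 146 (1992).
24. M. Zworski, Sharp polynomial bounds on the number of scattering poles of radial potentials, *J. Funct. Anal.* 82 (1989).
25. M. Zworski, Mathematical study of scattering resonances, *Bull. Math. Sci.* 7 (2017).
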